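\documentclass[a4paper,10pt]{article}

\usepackage{amssymb, amsmath, amsthm}
\usepackage{tikz}

\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{conjecture}[equation]{Conjecture}
\newtheorem{remark}[equation]{Remark}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem*{restateA}{Theorem~\ref{thrm:classification}}
\newtheorem*{restateB}{Corollary~\ref{cor:counterexample}}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\w}[1]{\mathsf{#1}}
\newcommand{\abar}{\overline{a}}

\title{The growth rate of connected essential surfaces\\ need not be an integer}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
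We construct a closed hyperbolic $3$--manifold in which the number of isotopy classes of connected essential surfaces of genus at most $g$ grows faster than $g^4$ but slower than $g^5$. It contains no non-orientable essential surface and so it disproves a conjecture of Dunfield, Garoufalidis and Rubinstein.

The growth comes from a three-parameter family of multicurves. Their integer coordinates admit piecewise-linear changes that preserve the number of components. The linear cells of these changes show that the connected members are too plentiful for quadratic growth and too sparse for cubic growth.

To pass to dimension three, we build any co-oriented trivalent train track into a closed $3$--manifold whose essential surfaces all come from the curves and arcs running along that track.
\end{abstract}

\noindent \textbf{Mathematics Subject Classification (2020):} 57K30, 57K32

\section{Introduction}

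Let $M$ be a closed, orientable, hyperbolic $3$--manifold. A closed, connected, orientable surface embedded in $M$ is \emph{essential} if it is incompressible and is not a sphere. A non-orientable one is \emph{essential} if the boundary of its regular neighbourhood is.

\begin{definition}
Let $a_M(g)$ be the number of isotopy classes of orientable essential surfaces of genus $g$ in $M$, and let
\[ \abar_M(g) := \sum_{h \leq g} a_M(h). \]
\end{definition}

Dunfield, Garoufalidis and Rubinstein \cite{DGR} counted \emph{disjoint unions} of essential surfaces by Euler characteristic. They showed that, when there is no non-orientable essential surface, this count is eventually quasi-polynomial. Their proof identifies such unions with lattice points in rational cones. Which of the lattice points give connected surfaces is a more delicate matter, and their computations led them to the following.

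\begin{conjecture}[{\cite{DGR}}]
\label{conj:DGR}
Suppose that $M$ contains no non-orientable essential surface. Then either $a_M(g) = 0$ for all large $g$, or there is an $s \in \NN$ such that $\abar_M(g) / g^s$ converges to a positive limit.
\end{conjecture}

They state this for a class of compact manifolds that also allows boundary. We show that it already fails for closed ones.

Our first step resembles the method by which Bell certifies reducibility of mapping classes \cite{Bell}. He records a multicurve by a vector of integers, so that mapping classes act piecewise linearly, and then works in one linear cell at a time. Bell searches each cell for a fixed vector. In Section~\ref{sec:multicurves} we instead use similar cells to count the connected members of one family of multicurves.

In Section~\ref{sec:books} we thicken a train track $\tau$ to a $3$--manifold $N(\tau)$. The curves and arcs that run along $\tau$ become surfaces in $N(\tau)$, which we call \emph{legal}. In Section~\ref{sec:caps} we close this manifold up in a way that creates no new essential surfaces and compresses all of the illegal ones:

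\begin{restateA}
For each track $\tau$ there is a closed, orientable, irreducible $3$--manifold $M \supset N(\tau)$ whose essential surfaces are, up to isotopy, exactly the connected legal surfaces. They are all orientable, non-separating and of genus at least two.
\end{restateA}

Lastly, in Section~\ref{sec:counting}, we choose tracks for which the count of Section~\ref{sec:multicurves} dominates all others. This gives:

\begin{restateB}
For each integer $k \geq 2$ there is a closed, orientable, hyperbolic $3$--manifold $M$, containing no non-orientable essential surface, such that
\[ \frac{\abar_M(g)}{g^{k+2}} \to \infty \quad \textrm{and} \quad \frac{\abar_M(g)}{g^{k+3}} \to 0. \]
In particular, Conjecture~\ref{conj:DGR} is false.
\end{restateB}

Together with estimates of Baragar, our bounds also identify the growth rate as $k + \beta$, where $2.43 < \beta < 2.48$ (Corollary~\ref{cor:exponent}). Our examples have positive first Betti number, so they do not settle the conjecture for knot exteriors in $S^3$.

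The model for Conjecture~\ref{conj:DGR} is Mirzakhani's count of simple closed curves on an orientable surface \cite{Mirzakhani}, and Lee's exact count for the knot $K13n586$ agrees with it \cite{Lee}. Curves on non-orientable surfaces are known to behave differently \cite{DanthonyNogueira, Gendulphe}. Indeed, Magee found the exponent $\beta$ in the count of one-sided curves on a thrice-punctured projective plane \cite{Magee}, using work of Gamburd, Magee and Ronan \cite{GMR}. However, one-sided curves thicken to non-orientable surfaces, which the conjecture excludes. Much of our construction is designed to remove these while keeping the exponent.

The piecewise-linear map that we use is due to Arnoux and Rauzy \cite{ArnouxRauzy}; see also \cite{DHS}. The strategy of drilling out level curves and refilling away from all boundary slopes follows Agol's construction of small $3$--manifolds \cite{Agol}.

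\subsection{Notation}

All $3$--manifolds are compact and orientable, and all surfaces in them are embedded. We use the word \emph{essential} as above in any closed irreducible $3$--manifold. We write:
\begin{itemize}
\item $\NN$ for the non-negative integers and $I$ for $[0,1]$,
\item $\|v\|$ for the sum of the entries of a non-negative vector $v$,
\item $e_1, e_2, e_3$ for the standard basis of $\mathbb{Z}^3$, and $\one$ for $(1,1,1)$, and
\item $\w{X}, \w{Y}, \ldots$ for words and for the branches of a train track.
\end{itemize}

\subsection{Tools}

We rely on three standard results. Groups act on trees without inversions, and an element or subgroup is \emph{elliptic} if it fixes a vertex.

\begin{lemma}[{\cite[Section~I.6.5]{Serre}}]
\label{lem:serre}
If $g_1, \ldots, g_r$ and all products $g_i g_j$ with $i < j$ are elliptic then $\langle g_1, \ldots, g_r \rangle$ is elliptic. \qed
\end{lemma}

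\begin{theorem}[{\cite[Theorem~10.2]{Hempel}}]
\label{thrm:product}
Let $R$ be an irreducible $3$--manifold and $S \subset \partial R$ a compact, connected surface other than a sphere. If $\pi_1(S) \to \pi_1(R)$ is an isomorphism then $(R, S) \cong (S \times I, S \times \{0\})$. \qed
\end{theorem}

\begin{theorem}[{\cite{Hatcher}}]
\label{thrm:hatcher}
Let $X$ be an irreducible $3$--manifold bounded by tori and let $T$ be one of them. For all but finitely many slopes on $T$, the Dehn filling $X'$ along that slope is irreducible and every closed, orientable, incompressible surface in $X'$ is isotopic into $X$. \qed
\end{theorem}

We recall how this form follows from Hatcher's paper. Finitely many branched surfaces suffice to carry, with positive weights, all incompressible, $\partial$--incompressible surfaces in $X$. Two surfaces carried in this way by the same branched surface have boundaries with total intersection number zero. So the surfaces whose boundary lies entirely in $T$ realise only finitely many slopes. After filling along any other slope, a reducing sphere or incompressible surface that meets the new core minimally must miss it.

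\section{Multicurves}
\label{sec:multicurves}

\begin{definition}
\label{def:gamma}
Let $v = (x,y,z) \in \NN^3$ be non-zero and let $n := \|v\|$. Divide $0, \ldots, 2n-1$ into six consecutive blocks of lengths $x, x, y, y, z, z$. The graph $\Gamma(v)$ has these $2n$ integers as vertices. Its edges join:
\begin{itemize}
\item corresponding points of the first and second blocks, of the third and fourth blocks, and of the fifth and sixth blocks, and
\item $i$ to $i + n$, for each $0 \leq i < n$.
\end{itemize}
Let $c(v)$ be the number of components of $\Gamma(v)$. We call $v$ \emph{connected} if $c(v) = 1$.
\end{definition}

Each vertex has degree two, so $\Gamma(v)$ is a union of circles. It is a multicurve on the closed non-orientable surface of genus four, with $v$ as its coordinates. We will only need the abstract graph.

\subsection{Changing coordinates}

Let $A_i$ be the matrix that replaces the $i$th entry of $v$ by $\|v\|$. Thus $A_1(x,y,z) = (x+y+z, y, z)$. The image of the non-negative octant under $A_i$ is the cell in which the $i$th entry is at least the sum of the other two. The inverses of these matrices are the linear pieces of the Arnoux--Rauzy map. The complement of the three cells is the open cone
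\[ H := \{ (x,y,z) : x < y + z, \; y < x + z, \; z < x + y \}. \]

\begin{lemma}
\label{lem:invariance}
The number $c(v)$ is unchanged by cyclically permuting the entries of $v$, and $c(A_i v) = c(v)$ for each $i$.
\end{lemma}

\begin{proof}
A labelling of the vertices by $0$ and $1$ is constant on components exactly when it spells a word $\w{X}^2 \w{Y}^2 \w{Z}^2$, with $\w{X}, \w{Y}, \w{Z}$ of lengths $x, y, z$, that is itself a square. So there are $2^{c(v)}$ such triples of words. A cyclic rotation of a square is a square, which proves the first claim. It therefore remains to consider $A_1$.

The square root of $\w{X}^2 \w{Y}^2 \w{Z}^2$ must have the form $\w{X}\w{P}$, where $\w{P}$ has length $y + z$. Cancelling $\w{X}$, we see that $2^{c(v)}$ is the number of solutions of
\[ \w{X} \w{Y}^2 \w{Z}^2 = \w{P} \w{X} \w{P} \]
with these lengths. In a solution for $A_1 v$, the word $\w{X}$ is at least as long as $\w{P}$ and so $\w{X} = \w{P} \w{X}'$. Cancelling $\w{P}$ gives $\w{X}' \w{Y}^2 \w{Z}^2 = \w{P} \w{X}' \w{P}$, which is a solution for $v$. This step is reversible, so $c(A_1 v) = c(v)$.
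\end{proof}

\begin{lemma}
\label{lem:hole}
The only connected vector in $H$ is $\one$.
\end{lemma}

\begin{proof}
Let $v = (x,y,z) \in H$ be integral, so that its entries are positive. By Lemma~\ref{lem:invariance} we may assume that $x \geq y, z$. Then
\[ x - z, \quad 2x - z, \quad 3x + y, \quad 3x + y + z, \quad 2x, \quad 2x + y \]
lie in the first, second, fifth, sixth, third and fourth blocks respectively. In this order they form a cycle of $\Gamma(v)$. So $v$ is connected exactly when $2\|v\| = 6$.
\end{proof}

\subsection{Counting connected vectors}

For a word $u = i_1 \cdots i_r$ in the letters $1, 2, 3$, let $A_u := A_{i_1} \cdots A_{i_r}$. The images of the open octant under $A_1$, $A_2$ and $A_3$ are disjoint from each other and from $H$. By induction, the cones $A_u H$ are pairwise disjoint. In particular the vectors $A_u \one$ are distinct. Let
\[ t(n) := \# \{ u : \| A_u \one \| \leq n \} \quad \textrm{and} \quad \kappa(n) := \# \{ v \textrm{ connected} : \|v\| \leq n \}. \]

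\begin{lemma}
\label{lem:compare}
Each $A_u \one$ is connected, and $\kappa(n) \leq 4 t(2n) + 3$.
\end{lemma}

\begin{proof}
The first claim follows from Lemmas~\ref{lem:invariance} and~\ref{lem:hole}.

Given a connected vector, apply some $A_i^{-1}$ for as long as this keeps the vector non-negative and reduces its norm. We stop either in $H$, and so at $\one$, or at a multiple of some $e_i$. As $c(m e_i) = m$, this multiple is $e_i$ itself, and then the previous vector, if there was one, was $e_i + e_j$ for some $j \neq i$. Hence each connected vector has the form $e_i$, $A_u \one$ or $A_u(e_i + e_j)$.

Now let $c_i := \| A_u e_i \|$. Appending the letter $i$ to $u$ adds $c_i$ to the other two of these numbers. So, by induction, they satisfy the triangle inequalities. Therefore
\[ \| A_u \one \| = c_1 + c_2 + c_3 \leq 2 \| A_u (e_i + e_j) \| \]
and so $\kappa(n) \leq 3 + t(n) + 3 t(2n)$.
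\end{proof}

\begin{proposition}
\label{prop:growth}
As $n \to \infty$, we have $t(n) / n^2 \to \infty$ and $t(n) / n^3 \to 0$.
\end{proposition}

\begin{proof}
The cone $A_u H$ is spanned by the three vectors $A_u(e_i + e_j)$. Their determinant is $\pm 2$ and each has norm at most $\| A_u \one \|$. So the part of this cone of norm at most one has volume at least $\frac{1}{3} \| A_u \one \|^{-3}$. As the cones are disjoint, $\sum_u \| A_u \one \|^{-3}$ converges. By dominated convergence, $t(n) / n^3 \to 0$.

For the other limit, note that $A_1$ and $A_2$ fix $z$ and act on $(p, q) := (x + z, y + z)$ by $(p,q) \mapsto (p + q, q)$ and $(p, q) \mapsto (p, p + q)$. Applying these two maps to $(1,1)$ gives a bijection between the words $u$ in the letters $1, 2$ and the coprime pairs $(a, b)$ of positive integers. Under this bijection $\| A_u v \| \leq (a + b) \|v\|$. Hence there is an absolute constant $\epsilon > 0$ such that, for each $v$ and all large $n$, at least $\epsilon n^2 / \|v\|^2$ of these words satisfy $\| A_u v \| \leq n$.

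Let $V$ be the set of all vectors of the form $A_3 A_{u'} \one$. The vectors $A_u v$, with $v \in V$ and $u$ a word in $1, 2$, come from distinct words. So
\[ \liminf_{n \to \infty} \frac{t(n)}{n^2} \geq \epsilon \sum_{v \in V} \|v\|^{-2}. \]
The right-hand side is positive, and this forces $\sum_{u'} \| A_{u'} \one \|^{-2}$ to diverge. Since $\| A_3 v \| \leq 2 \|v\|$, the right-hand side is in fact infinite.
\end{proof}

\section{Train tracks and books}
\label{sec:books}

\begin{definition}
A \emph{track} $\tau$ is a finite list of formal equations $\w{L} = \w{U} \w{V}$, called \emph{switches}, in which each letter occurs at most twice in total. The three positions in a switch are its \emph{large}, \emph{upper} and \emph{lower ports}. The upper and lower ports are \emph{small}. A letter that occurs twice is a branch joining two ports, and a letter that occurs once is \emph{terminal}. We require the resulting graph to be connected.
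\end{definition}

We thicken $\tau$ to a book of $I$--bundles, made from two kinds of piece. A \emph{page} is a product $\Theta \times I$, where $\Theta$ is a pair of pants or a once-holed torus. It has a \emph{top face} $\Theta \times \{1\}$, a \emph{bottom face} $\Theta \times \{0\}$ and one vertical annulus for each boundary circle of $\Theta$. A \emph{binding} is the product of a hexagon or an octagon with $S^1$. Alternate sides of the polygon give annuli along which we glue, and we call the annuli in between \emph{corners}. For each gluing we specify how the intervals match, and then match the circles so that the result is orientable.

For each switch $\sigma$, take four pair of pants pages $G^+$, $O^+$, $G^-$ and $O^-$, with their vertical annuli labelled $\partial_0$, $\partial_1$ and $\partial_2$. The \emph{inner} face is the bottom for $G^+$ and $O^+$, and the top for $G^-$ and $O^-$. The other face is \emph{outer}. We join these pages by three bindings, as in Figure~\ref{fig:bindings}:
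\begin{itemize}
\item The \emph{hub} is hexagonal. It is glued to $\partial_0 G^+$ and $\partial_0 G^-$, and its third gluing annulus is the large port. One corner, the \emph{cusp}, joins the inner faces of $G^+$ and $G^-$. The other two join the outer face of $G^+$ to the top of the large port, and the outer face of $G^-$ to its bottom.
\item For each sign there is an octagonal \emph{valve}, glued to $\partial_1$ and $\partial_2$ of both $G = G^\pm$ and $O = O^\pm$. One corner joins the inner face of $G$ at $\partial_1$ to the same face at $\partial_2$, and another does this for $O$. The remaining two join the outer faces of $G$ and $O$, one at $\partial_1$ and one at $\partial_2$.
\end{itemize}
The upper and lower ports are the annuli $\partial_0 O^+$ and $\partial_0 O^-$.

\begin{figure}[ht]
\centering
\begin{tikzpicture}[scale=0.85]
\draw[line width=2pt] (0,1.6) -- node[left] {$\partial_0 G^+$} (0,0.6);
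\draw[line width=2pt] (0,-0.6) -- node[left] {$\partial_0 G^-$} (0,-1.6);
\draw[line width=2pt] (2.6,0.6) -- node[right] {large port} (2.6,-0.6);
\draw (0,1.6) -- (2.6,0.6);
\draw (0,-1.6) -- (2.6,-0.6);
\draw (0,0.6) .. controls (0.7,0.4) and (0.7,-0.4) .. (0,-0.6);
\node at (-0.15,0) {cusp};
\draw[gray] (0,1.3) -- (2.6,0.3);
\draw[gray] (0,-1.3) -- (2.6,-0.3);
\draw[gray,dashed] (0,0.9) .. controls (1.2,0.6) and (1.2,-0.6) .. (0,-0.9);
\begin{scope}[xshift=6.8cm]
\draw[line width=2pt] (0,1.6) -- node[left] {$\partial_1 G$} (0,0.6);
\draw[line width=2pt] (0,-0.6) -- node[left] {$\partial_2 G$} (0,-1.6);
\draw[line width=2pt] (3,1.6) -- node[right] {$\partial_1 O$} (3,0.6);
\draw[line width=2pt] (3,-0.6) -- node[right] {$\partial_2 O$} (3,-1.6);
\draw (0,1.6) -- (3,1.6);
\draw (0,-1.6) -- (3,-1.6);
\draw (0,0.6) .. controls (0.7,0.5) and (0.7,-0.5) .. (0,-0.6);
\draw (3,0.6) .. controls (2.3,0.5) and (2.3,-0.5) .. (3,-0.6);
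\draw[gray] (0,1.3) -- (3,1.3);
\draw[gray] (0,-1.3) -- (3,-1.3);
\draw[gray] (0,0.9) .. controls (1.2,0.8) and (1.2,-0.8) .. (0,-0.9);
\end{scope}
\end{tikzpicture}
\caption{Cross-sections of a hub and a valve. The dashed arc is an illegal turn.}
\label{fig:bindings}
\end{figure}

Now glue the two ports of each branch together, top to top. To each terminal port glue a once-holed torus page, again top to top. We call the result the \emph{book} $N = N(\tau)$. Every page has Euler characteristic $-1$.

For each switch $\sigma$, the inner faces of $G^+$ and $G^-$ together with the cusp form a four-holed sphere $T_\sigma$. Two corners of the valves close this up to a component $F_\sigma$ of $\partial N$ of genus two. No other face lies in $F_\sigma$.

\subsection{Normal surfaces}

A closed surface in $N$ is \emph{normal} if it meets each page in level surfaces, called \emph{sheets}, and each binding in annuli $a \times S^1$, where the arc $a$ joins two different gluing sides. Every such arc has an endpoint on a page. So a non-empty normal surface $S$ has at least one sheet, and $-\chi(S)$ is its number of sheets.

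\begin{lemma}
\label{lem:normal}
The book $N$ is irreducible, its pieces are $\pi_1$--injective and its boundary is incompressible. Every closed, connected, orientable, incompressible surface in $N$, other than a sphere, is isotopic to a normal one.
\end{lemma}

\begin{proof}
The pieces are handlebodies glued along $\pi_1$--injective annuli, which gives the first two claims.

Suppose that $D$ is a compressing disc for $\partial N$ that meets these annuli minimally. Then it meets them only in spanning arcs. An outermost arc would give a path, within a single face or corner, between the two boundary circles of a gluing annulus. But in each piece those circles lie on different faces or corners. So $D$ lies in one piece, which is impossible as faces and corners are $\pi_1$--injective.

Finally, isotope an incompressible surface to meet the gluing annuli minimally. It then meets them in core circles and meets each piece in incompressible surfaces, none of which is parallel into a gluing annulus. In a page such a surface is a level \cite[Proposition~3.1]{Waldhausen}, and in a binding it is an annulus of the required form.
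\end{proof}

\begin{lemma}
\label{lem:valve}
Let $S$ be a normal surface and consider a valve between pages $G$ and $O$. For some $p, q \in \NN$, each of the $p$ innermost sheets of $G$ and each of the $q$ innermost sheets of $O$ is joined to itself by an annulus from $\partial_1$ to $\partial_2$. The remaining sheets of $G$ and $O$ are joined in order, along both $\partial_1$ and $\partial_2$.
\end{lemma}

\begin{proof}
Suppose that $c_j$ arcs run from $\partial_j G$ to $\partial_j O$, that $d_1$ run from $\partial_1 G$ to $\partial_2 O$ and that $d_2$ run from $\partial_2 G$ to $\partial_1 O$. Each sheet meets both $\partial_1$ and $\partial_2$, so
\[ c_1 + d_1 = c_2 + d_2 \quad \textrm{and} \quad c_1 + d_2 = c_2 + d_1. \]
Hence $c_1 = c_2$ and $d_1 = d_2$. Arcs of the last two types would cross, so $d_1 = d_2 = 0$. Disjointness now determines the order.
\end{proof}

We call these $p + q$ annuli \emph{tubes}. An \emph{end} of $S$ is a tube or a sheet in a terminal page.

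\subsection{Legal surfaces}

\begin{definition}
A normal surface is \emph{legal} if, in each hub, none of its annuli joins $G^+$ to $G^-$. Its \emph{weight} $w(\w{U})$ on a letter $\w{U}$ is the number of circles in which it meets the corresponding port.
\end{definition}

At a switch $\w{L} = \w{U} \w{V}$ whose valves contain $p^\pm$ and $q^\pm$ tubes, the weights of a legal surface satisfy
\begin{equation}
\label{eq:switch}
w(\w{L}) = w(\w{U}) + w(\w{V}) + p^+ + p^- - q^+ - q^-.
\end{equation}
The weights and the numbers of tubes determine the surface up to isotopy. Conversely, any weights in $\NN$ that satisfy $w(\w{L}) = w(\w{U}) + w(\w{V})$ at each switch come from a legal surface without tubes. In that case the circles on a large port are, from the top down, those coming from the upper port followed by those coming from the lower port.

\begin{lemma}
\label{lem:legal}
Let $S$ be a connected legal surface.
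\begin{enumerate}
\item The upward co-orientations of the sheets extend to a co-orientation of $S$.
\item The sheets form either a closed chain with no ends or a linear chain with exactly two ends.
\item If this chain enters a switch through a small port then it either stops at a tube or leaves through the large port. If it enters through the large port then it either stops at a tube or leaves through a small port.
\end{enumerate}
\end{lemma}

\begin{proof}
Each arc allowed in a hub or a valve is parallel to a corner other than the cusp. Each such corner joins a top to a top or a bottom to a bottom, and ports are glued top to top. This proves the first claim.

By Lemma~\ref{lem:valve}, the circles $\partial_1$ and $\partial_2$ of a sheet are either joined by a tube or both lead to the same sheet. So each sheet has two neighbours, one of which may be replaced by an end. This proves the second claim, and the third restates legality. \qedhere
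\end{proof}

\section{Closing up the book}
\label{sec:caps}

We will fill in $\partial N$ with handlebodies that essential surfaces can be pushed out of. The following algebraic condition makes this possible.

\begin{definition}
Let $Y$ be a handlebody and $Z \subset Y$ a finite disjoint union of curves and surfaces. We say that $Z$ \emph{pins} $Y$ if $\pi_1(Y)$ is elliptic in every action on a tree in which the fundamental group of each component of $Z$ is elliptic.
\end{definition}

\begin{lemma}
\label{lem:push}
Let $M$ be a closed, irreducible $3$--manifold. Suppose that $Y \subset M$ is a handlebody pinned by $Z \subset \partial Y$ and that $K \subset M - Y$ is compact. Then every orientable essential surface $S$ that misses $Z \cup K$ is isotopic to one that misses $Y \cup K$.
\end{lemma}

\begin{proof}
Among the surfaces that are isotopic to $S$ and miss $Z \cup K$, choose one that meets $\partial Y$ in the fewest circles. Suppose that $S \cap Y$ has a compressing disc $D$ in the interior of $Y$. Then $\partial D$ bounds a disc $D' \subset S$, which must meet $\partial Y$. Replacing $D'$ by $D$ gives an isotopic surface, as $M$ is irreducible. It still misses $Z \cup K$ and it meets $\partial Y$ in fewer circles, which is a contradiction.

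Hence $S \cap Y$ is $\pi_1$--injective in $Y$ and splits $\pi_1(Y)$ as a graph of groups. Each component of $Z$ lies in a vertex space, so $\pi_1(Y)$ fixes a vertex of the Bass--Serre tree. That is, some component $Y_0$ of $Y$ cut along $S$ carries the whole of $\pi_1(Y)$. It follows that each component $R$ of the closure of $Y - Y_0$ meets $Y_0$ in a single component $S_0$ of $S \cap Y$, and that $\pi_1(S_0) \to \pi_1(R)$ is an isomorphism.

By Theorem~\ref{thrm:product}, each such $R$ is a product. So $Y$ is obtained from $Y_0$ by adding collars. Thus there is an ambient isotopy, supported in an arbitrarily small neighbourhood of $Y$, that carries $Y$ into the interior of $Y_0$. Its inverse carries $S$ off $Y$ and fixes $K$.
\end{proof}

\subsection{Small caps}

Fix a switch $\sigma$. Let $\alpha$ be the core of its cusp and let $b^+$ and $b^-$ be the cores of the two annuli of $F_\sigma - T_\sigma$. These three curves form a pants decomposition of $F_\sigma$.

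Choose a curve $\delta \subset T_\sigma$ that partitions the four boundary circles in the same way as $\alpha$ but is not isotopic to $\alpha$. For example, apply to $\alpha$ a Dehn twist about a curve in $T_\sigma$ that crosses it. A \emph{small cap} is a handlebody $Q_\sigma$, glued to $F_\sigma$, in which such a curve $\delta$ bounds a disc that cuts $Q_\sigma$ into two solid tori with longitudes $b^+$ and $b^-$. Regluing a small cap by Dehn twists about $\alpha$, $b^+$ and $b^-$ gives another small cap.

\begin{lemma}
\label{lem:small_cap}
The curves $\alpha$, $b^+$ and $b^-$ pin $Q_\sigma$, and each is non-trivial in $\pi_1(Q_\sigma)$.
\end{lemma}

\begin{proof}
Suppose that $\pi_1(Q_\sigma)$ acts on a tree with these three curves elliptic. The map $\pi_1(T_\sigma) \to \pi_1(Q_\sigma)$ is onto, so it suffices to show that $\pi_1(T_\sigma)$ is elliptic. This group is an amalgam over $\langle \alpha \rangle$ of two pants groups $\Pi^\pm = \langle \alpha, \rho^\pm \rangle$, where $\rho^\pm$ is a boundary circle of $T_\sigma$. All boundary circles of both pairs of pants are elliptic. So, by Lemma~\ref{lem:serre}, each $\Pi^\pm$ has a non-empty fixed subtree.

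Suppose that these subtrees are disjoint. Let $J$ be the shortest path between them, with endpoints $u^+$ and $u^-$. Then $\alpha$ fixes $J$. Hence $\rho^\pm$ moves the edge of $J$ at $u^\pm$, since otherwise $\Pi^\pm$ would fix that edge.

Put $\delta$ in minimal position with $\alpha$. In each pair of pants, it consists of arcs from $\alpha$ to $\alpha$ that separate the other two boundary circles. So $\delta = g_1 h_1 \cdots g_r h_r$ with $r \geq 1$, where each $g_i$ lies in the double coset of $\langle \alpha \rangle$ containing $\rho^+$ or its inverse, and likewise for $h_i$ and $\rho^-$. Thus $g_i$ fixes $u^+$ and moves the edge of $J$ there, and $h_i$ does the same at $u^-$. Therefore
\[ J, \quad g_1 J, \quad g_1 h_1 J, \quad \ldots, \quad g_1 h_1 \cdots g_r J \]
concatenate, without backtracking, to a path from $u^-$ to $\delta u^-$. This is impossible since $\delta$ is trivial in $\pi_1(Q_\sigma)$. So the subtrees meet, as required.

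Finally, $\pi_1(Q_\sigma) = \langle b^+ \rangle * \langle b^- \rangle$. If $\alpha$ were trivial then the action on the tree of this free product would contradict the first claim.
\end{proof}

\subsection{The large cap}

Let $\Sigma$ be a disc with $m$ holes arranged in a row, and let $a_1, \ldots, a_m$ be the standard generators of $\pi_1(\Sigma)$. Let
\[ \emptyset = \Sigma_0 \subset \Sigma_1 \subset \cdots \subset \Sigma_m = \Sigma \]
be nested subsurfaces, where $\Sigma_i$ is a disc with the first $i$ holes. Let $L_i$ be the multicurve in the interior of $\Sigma_i$ made of the $i$ nested curves that enclose holes $j$ to $i$, for $1 \leq j \leq i$. These curves represent the elements $a_j \cdots a_i$. The \emph{large cap} is the genus $m$ handlebody $C := \Sigma \times [0, m+1]$, together with the link
\[ L_C := \bigcup_{i=1}^m L_i \times \{i\}. \]

\begin{lemma}
\label{lem:large_cap}
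Let $\psi$ be a homeomorphism of $\Sigma$ that is supported in $\Sigma_{i-1}$ and fixes its boundary. Then the handlebody $\Sigma_i \times [i-1, i]$ is pinned by
\[ \big( \Sigma_{i-1} \times \{i-1\} \big) \cup \big( \psi(L_i) \times \{i\} \big). \]
Consequently $L_C$ pins $C$.
\end{lemma}

\begin{proof}
The map $\psi$ fixes $a_i$ and induces an automorphism of $\pi_1(\Sigma_{i-1})$. So the elements $g_j := \psi(a_j \cdots a_{i-1})$, for $j < i$, generate $\pi_1(\Sigma_{i-1})$. The curves of $\psi(L_i)$ represent $a_i$ and the products $g_j a_i$. If these and $\pi_1(\Sigma_{i-1})$ are elliptic then Lemma~\ref{lem:serre} applies to $g_1, \ldots, g_{i-1}, a_i$. The last claim follows by induction on $i$, taking $\psi$ to be the identity.
\end{proof}

\subsection{Filling}

\begin{proposition}
\label{prop:filling}
The book $N$ embeds in a closed, irreducible $3$--manifold $M$ such that:
\begin{enumerate}
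\item the closure of $M - N$ consists of a small cap $Q_\sigma$ for each switch and exactly one further component $C^+$, and
\item every orientable essential surface in $M$ is isotopic into $N$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take the components of $\partial N$ other than the $F_\sigma$ and connect them by attaching $1$--handles in the pattern of a tree. This gives an irreducible manifold $N^+$ whose boundary consists of the $F_\sigma$ and one further surface $F$, of genus $m \geq 2$. Glue a small cap to each $F_\sigma$ and glue the large cap $C$ to $F$ in any way.

Let $\Lambda$ be a pants decomposition of $\partial N^+$ that consists of $\alpha$, $b^+$ and $b^-$ on each $F_\sigma$, and of non-separating curves on $F$. Let $X$ be the exterior of the link $\Lambda \cup L_C$ in the closed manifold that we have built.

We first claim that $X$ is irreducible. The pants of $\partial N^+ - \Lambda$ cut it into copies of $N^+$, the small caps and the exterior of $L_C$ in $C$. All of these are irreducible; for the last, note that no component of $L_C$ is null-homotopic in $C$. So it suffices to check that no curve of $\Lambda$ bounds a disc in any of them.
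\begin{itemize}
\item For a small cap this is Lemma~\ref{lem:small_cap}.
\item A compressing disc for $C$ that misses $L_C$ would give a non-trivial splitting of $\pi_1(C)$ in which every component of $L_C$ is elliptic. This contradicts Lemma~\ref{lem:large_cap}.
\item As $\partial N$ is incompressible in $N$, each $F_\sigma$ is incompressible in $N^+$. For the same reason, a curve in $F$ that bounds a disc in $N^+$ also bounds one in the union of the $1$--handles with a collar of $\partial N$. As the handles form a tree, $H_1(F)$ injects into the homology of this union. So such a curve separates $F$.
\end{itemize}
This proves the claim.

Each component of $\Lambda \cup L_C$ is framed by the surface that it lies in, either $\partial N^+$ or a level of $C$. We fill the boundary tori of $X$ one at a time. At each step we use a slope $1/n$ with respect to this framing that avoids the finitely many exceptions of Theorem~\ref{thrm:hatcher}. The resulting closed manifold $M$ is irreducible, and each orientable essential surface in it can be isotoped off the cores of all of the filling tori.

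A $1/n$ surgery amounts to cutting along the framing surface and regluing by a power of the Dehn twist about the curve. Hence $M$ is again the union of $N^+$, a small cap on each $F_\sigma$ and a handlebody $C \cong \Sigma \times [0, m+1]$. The cores are the curves of $\Lambda$ and the multicurves $\psi_i(L_i) \times \{i\}$. Here $\psi_i$ is a product of Dehn twists about curves of $L_1, \ldots, L_{i-1}$, and so is supported in $\Sigma_{i-1}$. Taking $C^+$ to be the union of $C$ and the $1$--handles gives the first conclusion.

Now let $S$ be an orientable essential surface that misses the cores. We apply Lemma~\ref{lem:push} repeatedly. First we push $S$ off each $Q_\sigma$, using Lemma~\ref{lem:small_cap}. Then we push it off $\Sigma_i \times [i-1, i]$ for $i = 1, \ldots, m$ in turn, using Lemma~\ref{lem:large_cap}. At each step $K$ consists of the small caps already cleared and the cores needed in later steps. At the end, $S$ misses the small caps and $\Sigma \times [m-1, m]$. So it can be isotoped off $C$ too, and then lies in $N^+$. Being incompressible, it can be isotoped off the cocores of the $1$--handles and so into $N$.
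\end{proof}

\begin{theorem}
\label{thrm:classification}
For each track $\tau$ there is a closed, orientable, irreducible $3$--manifold $M \supset N(\tau)$ whose essential surfaces are, up to isotopy, exactly the connected legal surfaces. They are all orientable, non-separating and of genus at least two.
\end{theorem}

\begin{proof}
Let $M$ be given by Proposition~\ref{prop:filling}. By Lemma~\ref{lem:normal}, each orientable essential surface $S$ is isotopic to a normal one, and so has $\chi(S) < 0$.

Suppose that this normal surface is not legal at the switch $\sigma$. Then the innermost sheets of $G^+$ and $G^-$ are joined next to the cusp and form a parallel copy of $T_\sigma$. The copy of $\delta$ in it bounds a disc, running through $Q_\sigma$, whose interior misses $S$. If this curve also bounded a disc in $S$ then that disc would contain a boundary circle of the copy of $T_\sigma$. But these circles are non-trivial in $\pi_1(N)$. So $S$ is compressible, which is a contradiction. Hence $S$ is legal.

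For the converse we construct a $1$--cycle $\zeta$ in $M$. Both faces of each page $O^\pm$, and of each terminal page, lie on $C^+$. So an upward fibre of such a page closes up through $C^+$ to a loop. For each switch there is also a loop that runs up a fibre of $G^-$, across $Q_\sigma$, up a fibre of $G^+$ and back through $C^+$. Let $\zeta$ be the sum of all of these loops. It meets $N$ in exactly one upward fibre of each page. Thus every oriented normal surface $S'$ satisfies
\begin{equation}
\label{eq:calibration}
| \zeta \cdot S' | \leq -\chi(S').
\end{equation}
By the first paragraph, so does every oriented essential surface.

Now let $S$ be a connected legal surface. By Lemma~\ref{lem:legal} it is orientable and can be oriented so that $\zeta \cdot S = -\chi(S) > 0$. In particular it is non-separating. Suppose that it is compressible and compress it as far as possible. We obtain a homologous union of spheres, which bound balls, and essential surfaces $S_i$ with $\sum -\chi(S_i) < -\chi(S)$. Applying \eqref{eq:calibration} to each $S_i$ gives $\zeta \cdot S < -\chi(S)$, which is a contradiction. So $S$ is essential.

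Finally, a non-orientable essential surface would have a regular neighbourhood bounded by a separating, orientable essential surface. We have just shown that there are none of these.
\end{proof}

\begin{remark}
\label{rem:homology}
The loop through a page $O^\pm$ meets an upwardly co-oriented legal surface positively, once for each circle on the adjacent small port. So the weights on the small ports are determined by the homology class of the surface. In particular they are isotopy invariants.
\end{remark}

\section{Counting essential surfaces}
\label{sec:counting}

The valves that let us compress illegal surfaces also let legal ones stop. So we must count arcs as well as closed curves, and Section~\ref{sec:multicurves} says nothing about arcs that stop at arbitrary places. We deal with these by adding two spiralling tails to the track. Each tail multiplies the number of surfaces entering it by a power of $g$, but it uses up one of their two ends.

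Fix $k \geq 2$. The track $\tau_k$ has a \emph{core} consisting of the eight switches
\begin{gather*}
\w{X}_1 = \w{P}_1 \w{X}, \qquad \w{X}_2 = \w{P}_k \w{X}, \qquad \w{U}_1 = \w{X}_1 \w{X}_2, \qquad \w{U}_2 = \w{Y} \w{Y}, \\
\w{U}_3 = \w{Z} \w{Z}, \qquad \w{U}_4 = \w{U}_1 \w{U}_2, \qquad \w{E} = \w{U}_4 \w{U}_3, \qquad \w{E} = \w{W} \w{W}.
\end{gather*}
For each $1 \leq j \leq k$ it also has a \emph{spiral} consisting of the two switches
\[ \w{V}_j = \w{R}_j \w{P}_j \quad \textrm{and} \quad \w{V}_j = \w{P}'_j \w{R}_j. \]
Here $\w{P}'_j$ is the letter $\w{P}_{j+1}$ when $j \leq k - 2$, while $\w{P}'_{k-1}$ and $\w{P}'_k$ are terminal. The first $k - 1$ spirals form the \emph{first tail}, which is attached to the core along $\w{P}_1$. The last spiral is the \emph{second tail}, which is attached along $\w{P}_k$.

For a legal surface, let
\[ v := \big( w(\w{X}) + 1, \; w(\w{Y}), \; w(\w{Z}) \big) \quad \textrm{and} \quad r_j := w(\w{R}_j). \]

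\begin{lemma}
\label{lem:core}
Suppose that a legal surface has no tubes in the core and that $w(\w{P}_1) = w(\w{P}_k) = 1$. Then its sheets in the core form a single chain if and only if $v$ is connected.
\end{lemma}

\begin{proof}
Write $v = (x,y,z)$ and $n = \|v\|$. The surface meets the port $\w{E}$ in $2n$ circles, which we number from the top, and every chain in the core passes through this port. On one side, the switch $\w{E} = \w{W} \w{W}$ joins circle $i$ to circle $i + n$. On the other side, the circles divide into blocks of lengths $x, x, y, y, z, z$. These are joined in pairs as in Definition~\ref{def:gamma}, except that circles $0$ and $x$ lead to $\w{P}_1$ and $\w{P}_k$ instead of to each other.

So the chains correspond to the components of $\Gamma(v)$ with one edge deleted. As $\Gamma(v)$ is a union of circles, deleting an edge does not change the number of components.
\end{proof}

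\begin{lemma}
\label{lem:tails}
If a connected legal surface has $w(\w{P}_1) > 0$ and $w(\w{P}_k) > 0$ then $v$ is connected.
\end{lemma}

\begin{proof}
Follow the chain of sheets into a tail. By Lemma~\ref{lem:legal}, it crosses each switch $\w{V}_j = \w{R}_j \w{P}_j$ only from a small port to the large one, and each switch $\w{V}_j = \w{P}'_j \w{R}_j$ only from the large port to a small one. So it can never return to the core and must reach an end within that tail.

Thus each circle on $\w{P}_1$ or $\w{P}_k$ leads to its own end. There are only two ends, so $w(\w{P}_1) = w(\w{P}_k) = 1$ and there are no tubes in the core. The sheets in the core form a single chain, and so Lemma~\ref{lem:core} applies.
\end{proof}

\begin{theorem}
\label{thrm:bounds}
Let $M$ be the manifold given by Theorem~\ref{thrm:classification} for $\tau_k$. Then $M$ is hyperbolic and there are constants $\epsilon, K > 0$ such that, for all large $g$,
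\[ \epsilon g^k \, t(\epsilon g) \leq \abar_M(g) \leq K g^k \, t(K g). \]
\end{theorem}

\begin{proof}
For the upper bound it suffices to count the connected legal surfaces with at most $2g - 2$ sheets. All of their weights are at most $2g$. Since they have at most two ends, there are only $O(1)$ possibilities for the numbers of tubes and the terminal weights. Once these are fixed, \eqref{eq:switch} determines all other weights from the $k + 3$ numbers
\[ w(\w{X}), \quad w(\w{Y}), \quad w(\w{Z}), \quad r_1, \quad \ldots, \quad r_k. \]
To see this, work inwards along each tail from its terminal letter and then through the core in the order listed.

If $w(\w{P}_1) = 0$ then the surface either lies in the first tail or misses it. Either way one of these $k + 3$ numbers is zero, and the same holds if $w(\w{P}_k) = 0$. So there are $O(g^{k+2})$ such surfaces. For all of the others, $v$ is connected by Lemma~\ref{lem:tails}. So there are $O(g^k \kappa(6g + 1))$ of them. The upper bound now follows from Lemma~\ref{lem:compare}, since the term $O(g^{k+2})$ is absorbed by Proposition~\ref{prop:growth}.

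For the lower bound, choose any $v = A_u \one$ and any $r_1, \ldots, r_k \in \NN$. These determine a legal surface without tubes in which $w(\w{P}_j) = w(\w{P}'_j) = 1$ and $w(\w{V}_j) = r_j + 1$ for each $j$. Number the circles on $\w{V}_j$ from the top by $0, \ldots, r_j$. Then $\w{P}_j$ leads to circle $r_j$, each circle $i \geq 1$ leads through $\w{R}_j$ to circle $i - 1$, and circle $0$ leads to $\w{P}'_j$. So each tail contains a single chain. By Lemmas~\ref{lem:compare} and~\ref{lem:core}, so does the core. The surface is therefore connected, and hence essential.

It has $O(\|v\| + r_1 + \cdots + r_k)$ sheets. So there is an $\epsilon' > 0$ such that its genus is at most $g$ whenever $\|v\|$ and all of the $r_j$ are at most $\epsilon' g$. By Remark~\ref{rem:homology}, different choices give non-isotopic surfaces. This proves the lower bound.

By the same remark, changing only $r_1$ gives two surfaces whose homology classes are linearly independent. So $b_1(M) \geq 2$, and $M$ is a Haken manifold with no incompressible torus. It is not Seifert fibred, since a closed Seifert fibred space with no incompressible torus has $b_1 \leq 1$. Hence it is hyperbolic by Thurston's theorem for Haken manifolds \cite{Thurston}.
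\end{proof}

Combining this with Proposition~\ref{prop:growth} gives our main result:

\begin{corollary}
\label{cor:counterexample}
For each integer $k \geq 2$ there is a closed, orientable, hyperbolic $3$--manifold $M$, containing no non-orientable essential surface, such that
\[ \frac{\abar_M(g)}{g^{k+2}} \to \infty \quad \textrm{and} \quad \frac{\abar_M(g)}{g^{k+3}} \to 0. \]
In particular, Conjecture~\ref{conj:DGR} is false. \qed
\end{corollary}

Appending $\|v\|$ to each vector $v = A_u \one$ turns these vectors into the Euclid tree that Baragar associates to the Markoff--Hurwitz equation in four variables. He showed that $\log t(n) / \log n$ converges to a constant $\beta$ \cite{Baragar1}, and that $2.430 < \beta < 2.477$ \cite{Baragar2}. So Theorem~\ref{thrm:bounds} also gives:

\begin{corollary}
\label{cor:exponent}
The manifolds of Corollary~\ref{cor:counterexample} satisfy $\abar_M(g) = g^{k + \beta + o(1)}$. \qed
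\end{corollary}

\end{document}
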